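\documentclass[11pt,reqno]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\calO}{\mathcal{O}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\APerf}{APerf}
\DeclareMathOperator{\DAlg}{DAlg}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
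\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Quotients without flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which derived groupoids of finite type with affine stabilizers have a quotient. Neither flatness nor properness is assumed: the quotient exists as a formal algebraic stack exactly when the groupoid satisfies excision on valuation rings. This follows from a necessary and sufficient representability criterion for formal algebraic stacks, which has no axiom on effectivity or versality. The proof combines Tannaka duality with a non-archimedean analogue of Kuhlmann's mapping theorem.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

This paper is about the existence of stacks. Tannaka duality has two halves. The first recovers maps between stacks from tensor functors. The second produces a stack: a fibre functor gives a groupoid, and one passes to the quotient. Both were originally proved under flatness hypotheses. Building on work of Lurie, Bhatt and Halpern-Leistner removed flatness from the first half \cite[Theorem 1.4 and Lemma 3.13]{BHL}:

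\begin{theorem}[Bhatt--Halpern-Leistner]\label{thm:BHL}
Let $V$ be a noetherian algebraic stack with quasi-affine diagonal, and let $S$ be a scheme. Then maps $S\to V$ are equivalent to symmetric monoidal functors $\APerf(V)^{cn}\to\APerf(S)^{cn}$ that preserve finite colimits.
\end{theorem}

They use this to algebraize formal points, and to show that certain diagrams of non-flat maps are colimit diagrams. In each case the stack is given in advance. The second half, which has to construct the stack, rests on the following result \cite[Theorem 6.1]{A74}:

\begin{theorem}[Artin]\label{thm:Artin}
The quotient of an algebraic space by a flat groupoid of finite presentation is an algebraic stack.
\end{theorem}

For classical groupoids, little survives without flatness. The equivalence relation that collapses a line in $\mathbf{P}^2$ has no quotient, and finite set-theoretic equivalence relations can also fail to have one \cite{Ko}. However, a groupoid that does come from a map $X\to Y$ carries more structure, because the fibre products $X\times_Y\dots\times_YX$ can be derived. It is therefore natural to ask which \emph{derived} groupoids have quotients. We answer this question for groupoids of finite type with affine stabilizers.

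\subsection{Representability results}

Fix an excellent base ring $k$ of finite Krull dimension. We work in derived algebraic geometry over $k$; the conventions are in \S\ref{ss:notation}. A \emph{formal algebraic stack} is a prestack with finite type diagonal which is the colimit of a sequence of nil-immersions between algebraic stacks of finite type. Such objects cannot be avoided: if $k$ is a field and $B$ is a complete noetherian local $k$-algebra with residue field $k$, then the quotient of $\Spec(k)$ by $\Spec(k\otimes^L_Bk)$ is $\Spf(B)$. A valuation ring is called \emph{aic} if its fraction field is algebraically closed.

\begin{theorem}\label{thm:quotient}
Let $X_\bullet$ be a groupoid in derived algebraic spaces of finite type, with affine stabilizers. The following are equivalent:
\begin{enumerate}
\item $X_\bullet$ is the \v{C}ech nerve of an $h$-cover $X_0\to Y$ of a formal algebraic stack $Y$.
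\item For every aic valuation ring $W$ over $k$ and every prime $\fp\subset W$, the functor of groupoids
\[ X_\bullet(W)\to X_\bullet(W_\fp)\times_{X_\bullet(\kappa(\fp))}X_\bullet(W/\fp)\]
is essentially surjective.
\end{enumerate}
In this case $Y$ is the colimit of $X_\bullet$ in $h$-sheaves, so it is unique, and $\APerf(Y)\simeq\Tot\APerf(X_\bullet)$.
\end{theorem}

Condition (2) only sees reduced test rings. Thus, once a derived structure is present, no infinitesimal obstruction to forming the quotient remains. We deduce Theorem \ref{thm:quotient} from an intrinsic description of formal algebraic stacks. Artin's criteria do not apply to these, since their versal deformations are usually not effective.

\begin{theorem}\label{thm:criterion}
Let $Y$ be a finitary prestack with finite type diagonal and affine stabilizers. Then $Y$ is a formal algebraic stack if and only if it satisfies:
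\begin{enumerate}
\item[(D)] \emph{Descent:} $Y$ is an $h$-sheaf.
\item[(B)] \emph{Boundedness:} there is an $h$-cover $X\to Y$ with $X$ a scheme of finite type.
\item[(E)] \emph{Excision:} $Y(W)\to Y(W_\fp)\times_{Y(\kappa(\fp))}Y(W/\fp)$ is essentially surjective for every aic valuation ring $W$ over $k$ and every prime $\fp$.
\end{enumerate}
It is an algebraic stack of finite type if and only if it also satisfies:
\begin{enumerate}
\item[(A)] \emph{Arcs:} for every complete discrete valuation ring $\Lambda$, each map $\Spf(\Lambda)\to Y$ comes from a map $\Spec(\Lambda')\to Y$ after some extension $\Lambda\subset\Lambda'$ of complete discrete valuation rings.
\end{enumerate}
\end{theorem}

The deformation theory of $Y$ is not among the hypotheses; it is forced by (D) and the representability of the derived diagonal. The examples in \S\ref{sec:examples} show that (B), (E), the derived structure and the condition on stabilizers are all needed.

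\subsection{Applications to quotients and images}

Both going-down and going-up imply excision. So the flatness in Theorem \ref{thm:Artin} can be traded for either of two topological conditions:

\begin{corollary}\label{cor:groupoid}
Let $X_\bullet$ be as in Theorem \ref{thm:quotient}. If the source map $X_1\to X_0$ is universally open or universally closed, then the quotient exists as a formal algebraic stack.
\end{corollary}

The same argument constructs images inside moduli problems that need not be algebraic:

\begin{corollary}\label{cor:image}
Let $F$ be an $h$-sheaf with finite type diagonal and affine stabilizers. Let $f:X\to F$ be a representable map from an algebraic stack of finite type, which is universally open or universally closed. Then the subfunctor of $F$ consisting of maps that land set-theoretically in the image of $f$ is a formal algebraic stack.
\end{corollary}

\subsection{A key intermediate result}

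To algebraize a versal deformation $\Spf(B)\to Y$ as far as this is possible, we must know that the part of $\Spf(B)$ swept out by $X$ is cut out by an ideal. Condition (E) says only that this part is topologically closed. The following result bridges the gap.

\begin{theorem}\label{thm:introK}
Let $\Spf(C)\to\Spf(B)$ be an adic map of finite type between quasi-excellent affine formal schemes. If the induced map of adic generic fibres has closed image, then this image is Zariski closed.
\end{theorem}

Here ``closed'' refers to Huber's topology, so points of higher rank matter. For example, the inclusion of a smaller closed disc in a larger one does not have closed image.

\subsection{Relation to existing work}

Our induction, which separates an open part from the completion along its complement, is modelled on Artin's theorem on contractions \cite{A70}. The closest precedent for Corollary \ref{cor:image} is the theorem of Emerton and Gee \cite{EG} on images of proper maps. They work with classical stacks and arbitrary stabilizers, and assume that the image has effective noetherian versal rings; neither result contains the other. Quotients by \emph{formal} derived groupoids were constructed by Gaitsgory and Rozenblyum \cite{GR} in characteristic $0$, as prestacks with deformation theory; see \cite{BMN} for related results in all characteristics. Condition (E) is the excision condition by which Bhatt and Mathew \cite{BM} single out arc-sheaves among $v$-sheaves. The derived $h$-topology comes from \cite{HLP}, and derived blow-ups from \cite{KST}.

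Theorem \ref{thm:introK} is an analogue of Kuhlmann's theorem on semi-proper holomorphic maps \cite{Ku}; quotients by semi-proper analytic equivalence relations were studied by Grauert \cite{Gra}. Our proof uses reductions of affinoid algebras and their valuations, in the spirit of Temkin \cite{Te}.

\subsection{Notation and conventions}\label{ss:notation}

A prestack is an accessible functor from truncated animated $k$-algebras to spaces, and $Y_\cl$ is its restriction to discrete rings. We write $|Y|$ for the set of equivalence classes of field-valued points. For derived objects, ``finite type'' means almost of finite presentation, including the usual quasi-compactness and quasi-separatedness conditions. Algebraic spaces and stacks are of finite type over $k$ unless another base is named. A prestack has \emph{finite type diagonal} if its diagonal is representable by algebraic spaces of finite type. A \emph{nil-immersion} is a surjective closed immersion of finite type.

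Let $\Aff$ be the $\infty$-category of truncated affine derived schemes of finite type. A prestack is \emph{finitary} if it preserves filtered colimits of $n$-truncated rings for each $n$; these are the same as presheaves on $\Aff$. A finite type map of schemes is an \emph{$h$-cover} if it is a universal submersion. In the noetherian case, this means that maps from valuation rings lift after an extension \cite{Ry}; extensions of valuation rings are always faithfully flat. An \emph{$h$-sheaf} is a finitary prestack that is a sheaf on $\Aff$ for the resulting topology. A map of finitary prestacks is an $h$-cover if it is locally surjective for this topology. An $h$-sheaf with finite type diagonal takes $(n+1)$-truncated values on $n$-truncated rings, so by the usual limit argument it satisfies fppf descent on all test rings.

We write $D(P)$ for quasi-coherent complexes on a prestack $P$, and $D^-(P)$ for the union of the subcategories $D^{\le n}(P)$. We write $\APerf(P)$ for almost perfect complexes, and $\DAlg(P)$ for possibly non-connective derived $\calO_P$-algebras \cite[\S4]{Rak}. Pullbacks and pushforwards of derived algebras are computed on underlying complexes.

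Given a ring $B$ with an ideal $I$ and a $B$-scheme $Z$, we write $Z^\circ$ for the complement of $V(I)$ and $\wh Z$ for the formal completion. For a $B$-algebra $C$ we put $C^\circ=\Spec(C)^\circ$, and $C\{1/g\}$ denotes a completed localization. If $B$ is noetherian, the formal completion of $\Spec(B)$ is $\colim\Spec(B/I^n)$ \cite[\S2.1]{HLP}. An \emph{admissible} blow-up is a blow-up along an ideal containing a power of $I$.

\section{Closed images of formal schemes}\label{sec:closed}

All rings in this section are discrete. Fix a noetherian $I$-adically complete ring $B$ with $B/I$ quasi-excellent, and a $B$-algebra $C$ topologically of finite type. By Gabber's theorem \cite{KS}, the rings $B$ and $C$, and all other completions that occur below, are quasi-excellent.

\begin{definition}
An \emph{analytic point} of $B$ is a map $B\to W$ to a valuation ring with $IW\ne0$ and $\bigcap I^nW=0$. Then $\fp=\sqrt{IW}$ has height one, and $W_\fp$ is also an analytic point. We say that $W$ \emph{lifts} if there is a $B$-algebra map $C\to W'$, for some extension $W'$ of $W$ that is again an analytic point. One may take $W'$ to be aic and complete.

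The map $B\to C$ \emph{has closed image} if $W$ lifts whenever $W_\fp$ does. It is \emph{rig-surjective} if, for each admissible blow-up $Z\to\Spec(B)$, the image of the strict transform of $\Spec(C)$ contains $Z_0:=Z\times_B\Spec(B/I)$.
\end{definition}

We will prove:

\begin{theorem}\label{thm:K}
Let $J\subset B$ be the radical ideal defining the closure of the image of $C^\circ$. If $B\to C$ has closed image, then $B/J\to C/JC$ is rig-surjective.
\end{theorem}

This implies Theorem \ref{thm:introK}. Indeed, $W$ is a specialization of $W_\fp$ in the adic generic fibre, so the hypothesis holds. The generic fibre of $\Spf(B/J)$ is the inverse limit of the spaces $Z_0$, and a closed subset that surjects onto each $Z_0$ is everything.

\subsection{Proof of Theorem \ref{thm:K}}

The main point is that the kernel of $B\to C$ localizes well.

\begin{lemma}\label{lem:strict}
Assume that $I=(\pi)$, that $C$ is normal and $\pi$-torsion free, and that $B\to C$ has closed image. Let $J$ be its kernel. Then the kernel of $B\{1/g\}\to C\{1/g\}$ is generated by $J$, for every $g\in B$.
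\end{lemma}

\begin{proof}
We may assume $J=0$. It is enough to show that $H:=C\cap B[1/\pi]$ is a finite $B$-module. For then $B\cap\pi^{n+N}C\subset\pi^nB$ for some $N$ and all $n$. That is, the kernel of $B/\pi^{n+N}\to C/\pi^{n+N}$ dies in $B/\pi^n$. This persists after inverting $g$, and passing to the limit gives the lemma.

Let $\fq_1,\dots,\fq_r$ be the primes of $C$ minimal over $\pi$. Let $v_i$ be the corresponding discrete valuations, normalized by $v_i(\pi)=1$, and choose $e$ so that they all take values in $\frac1e\Z$. By normality, $C$ is the subring of $C[1/\pi]$ on which $v:=\min v_i$ is non-negative.

We claim that the residue of each $h\in H$ in $\kappa(\fq_i)$ is integral over $B$. Let $\overline W$ be a valuation ring of $\kappa(\fq_i)$ containing the image of $B$, and let $W\subset C_{\fq_i}$ be its preimage. Then $W$ is an analytic point of $B$, and $W_\fp=C_{\fq_i}$ lifts. So there is a $B$-algebra map $C\to W'$ to an extension of $W$. Write $h=b/\pi^a$ with $b\in B$. Then $\pi^a$ divides $b$ in $C$, hence in $W'$, hence in $W$. Thus the residue of $h$ lies in every such $\overline W$, which proves the claim.

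For $\gamma\in\frac1e\Z_{\ge0}$, let $H_\gamma=\{h\in H: v(h)\ge\gamma\}$. The module $H_\gamma/H_{\gamma+1/e}$ embeds in $\bigoplus_iN_i$, where $N_i=H_\gamma/\{h\in H_\gamma:v_i(h)>\gamma\}$. If $N_i\neq0$, fix $h_0\in H_\gamma$ with $v_i(h_0)=\gamma$. For $h\in H_\gamma$, the element $hh_0^{e-1}/\pi^{e\gamma}$ lies in $H$. By the claim, taking its residue gives a $B$-linear injection of $N_i$ into the integral closure of $B$ in $\kappa(\fq_i)$. This closure is finite over $B$, since $B$ is a Nagata ring and $C/\pi$ is of finite type over $B$. As $H_1=\pi H$, we conclude that $H/\pi H$ is finite over $B$. Since $B$ is complete and $H\subset C$ is separated, $H$ is finite too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
We may assume $J=0$, so that $B$ is reduced and $B^\circ$ is dense. Let $Z$ be an admissible blow-up. After blowing up further, $I\calO_Z$ is invertible. Let $P$ be the normalization of the reduced strict transform of $\Spec(C)$. It is proper over $C$, and $P\to Z$ is affine and dominant.

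Let $\Spec(R)\subset Z$ be an open on which $I$ is principal, with preimage $\Spec(S)\subset P$. The map $\wh R\to\wh S$ has closed image. Indeed, let $W'$ be a complete aic analytic point of $\wh R$. A $B$-algebra map $C\to W'$ gives a $W'$-point of the strict transform. This lifts to the normalization, and so gives an $\wh R$-algebra map $\wh S\to W'$. Thus an analytic point of $\wh R$ lifts to $\wh S$ exactly when it lifts to $C$.

By Lemma \ref{lem:strict}, the kernels of the maps $\wh R\to\wh S$ form a coherent ideal on $\wh Z$. By Grothendieck's existence theorem, it comes from an ideal on $Z$. This ideal vanishes on $\wh P$, hence on $P$, hence is zero. So each $\wh R\to\wh S$ is injective, and the image of $P_0\to Z_0$ is dense. Being constructible, it contains the generic points of $Z_0$.

Now take $z'\in Z_0$, and choose $p\in P_0$ whose image $z$ specializes to $z'$. Choose a discrete valuation ring $W_1$ birationally dominating $\calO_{P,p}$, and a valuation ring of its residue field with centre $z'$ on $Z_0$. The composite valuation ring $W\subset W_1$ is an analytic point of $B$ with centre $z'$, and $W_\fp=W_1$ lifts. So $W$ lifts, and as above we get a $W'$-point of $P$ whose centre lies over $z'$.
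\end{proof}

\subsection{Local sections}

Rig-surjectivity lets us descend flatness, and so produce sections:

\begin{proposition}\label{prop:sections}
Assume that $B$ is reduced, $B^\circ$ is dense, and $B\to C$ is rig-surjective. Assume also that $(C\otimes_BC_1)^\circ\to C_1^\circ$ is flat for each quotient $C_1$ of $C$ that is finite over $B$. Then there are an admissible blow-up $Z$, an \'etale cover $\Spec(R)\to Z$, a finite faithfully flat $\wh R$-algebra $C'$, and a $B$-algebra map $C\to C'$.
\end{proposition}

\begin{proof}
We first show that if $\fb\subset B$ is an ideal and $b\in B$ maps into $\fb C$, then $b$ lies in the integral closure $\overline\fb$. Blow up $\fb+I^n+(b)$. The locus where $\fb+I^n$ fails to generate the resulting invertible ideal lies over $V(I)$, and misses the image of the strict transform. So it is empty, and $b\in\overline{\fb+I^n}$ for all $n$. As $I$ lies in the Jacobson radical, $b\in\overline\fb$ \cite[Corollary 6.8.5]{HS}.

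Next we show that $\Spf(C)\to\Spf(B)$ is flat at each rig-point. The hypotheses survive replacing $B$ by $B\{1/g\}$: admissible blow-ups extend from open subsets, and a quotient of $C\{1/g\}$ as in the argument below is a quotient of the completed localization of $C$ to which the flatness hypothesis is applied.\footnote{Precisely, we require the flatness hypothesis for each of the maps $B\{1/g\}\to C\{1/g\}$, and this is what is checked in Lemma \ref{lem:fibre}.} After such a replacement, the rig-point is a prime $\fq\in C^\circ$ such that $C/\fq$ is local, one-dimensional and finite over $B$. Let $\fm\subset B$ be its preimage, let $A=B_\fm$, and choose $\pi\in I\setminus\fm$. Put $E_n=(C/\fm^nC)[1/\pi]=(C/\fm^nC)\otimes_BA$, and let $A_n\subset E_n$ be the image of $A$. By the first paragraph and Rees's theorem for analytically unramified rings \cite[Theorem 9.1.2]{HS}, there is a constant $c$ with
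\[ \ker(A\to A_n)\subset\overline{\fm^nA}\subset\fm^{n-c}A \qquad (n\geq c).\]
The ideals of finite colength in $E_n$ intersect in $0$, and $A_n$ is artinian. So $A_n$ injects into an artinian quotient $E'$ of $E_n$. Let $C_1$ be the image of $C$ in $E'$. Since $C_1[1/\pi]=E'$ is artinian, so is $C_1/\pi$. The latter is of finite type over the artinian ring $B/(\fm^n,\pi)$, so $C_1$ is finite over $B$. By hypothesis, $E_n\otimes_{A_n}E'$ is flat over $E'$. Flatness descends along injective maps out of artinian rings \cite[Tag 051L]{St}, so $E_n$ is flat over $A_n$. Hence $E_n$ is flat over $A/\fm^nA$ for all $n$, and $C_\fq$ is flat over $A$ by the local criterion.

A map that is flat at all rig-points has flat strict transform over a suitable admissible blow-up $\wh Z$ \cite[Theorem 4.1]{BL}. This strict transform is also surjective, by hypothesis. Given a closed point $z\in Z_0$, choose a closed Cohen--Macaulay point of the fibre over $z$, and cut by lifts of a system of parameters there. Locally this gives a formal subscheme that is quasi-finite and flat over $\wh Z$ \cite[IV, 17.16.2]{EGA}. Over an \'etale neighbourhood of $z$ in $Z_0$, an open and closed part of it is finite and surjective \cite[IV, 18.12.1]{EGA}. After shrinking, this neighbourhood lifts to an affine \'etale $Z$-scheme. Finitely many of these cover $Z$, since all closed points of $Z$ lie in $Z_0$.
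\end{proof}

\section{Sheaves with affine stabilizers}

\subsection{Gluing}\label{ss:gluing}

In this subsection, $Y$ is an $h$-sheaf with finite type diagonal and affine stabilizers. We show that points of $Y$ can be glued along three kinds of squares. The underlying reason is that the diagonal of $Y$ is weakly quasi-affine in the sense of \cite[\S2.2]{BHL}. (See \cite{MS} for a systematic account of Tannaka duality with derived algebras.)

\begin{lemma}\label{lem:isom}
For each prestack $P$ and all $y,y'\in Y(P)$, there is an $\calA\in\DAlg(P)$, compatible with pullback, such that the space of isomorphisms $y\simeq y'$ is $\Map_{\DAlg(P)}(\calA,\calO_P)$. In particular, if $p:P\to T$ satisfies $\calO_T\simeq p_*\calO_P$, then $Y(T)\to Y(P)$ is fully faithful.
\end{lemma}

\begin{proof}
Let $\calA$ be the pushforward of the structure sheaf of $Q=\Isom(y,y')$. By base change, we may assume $P=\Spec(A)\in\Aff$. The fibres of $Q$ are affine. So if $M\in D(Q)$ has $\Gamma(Q,M)=0$, then $M\otimes_A\kappa=0$ for each residue field $\kappa$ of $A$. These fields generate $D(A)$ as a localizing subcategory, so $M=0$. Thus $\calO_Q$ is a compact generator, and $D(Q)\simeq D(\calA)$.

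Put $Q'=\Map_{\DAlg}(\calA,-)$, and choose an affine \'etale cover $Q_1\to Q$. The scheme $Q_1\times_QQ_1$ is quasi-affine, with algebra of functions $\calO(Q_1)\otimes_\calA\calO(Q_1)$. A quasi-affine scheme is corepresented by its derived algebra of functions \cite[Proposition 4.7]{MM}, so $Q_1\times_QQ_1=Q_1\times_{Q'}Q_1$. It remains to see that any map $\calA\to R$ to a test ring lifts \'etale locally to $Q_1$. Every cocontinuous symmetric monoidal functor $D(Q)\to D(R)$ comes from a map of the underlying spectral algebraic spaces \cite[Theorem 9.6.0.1]{SAG}. So $R\otimes_\calA\calO(Q_1)$ is, as an $E_\infty$-ring, the ring of functions on a quasi-affine \'etale cover of $\Spec(R)$. Inverting suitable elements of its $\pi_0$ gives the required \'etale cover. The last assertion follows by adjunction.
\end{proof}

\begin{lemma}\label{lem:image}
Consider a commutative square of quasi-compact separated derived schemes with final vertex $T$. Let $P=T_1\sqcup_{T_0}T_2$ be the pushout in prestacks of the other three vertices, and let $S\subset T$ be the image of $P\to T$. If $D^-(T')\simeq D^-(P\times_TT')$ for all affine $T'\to T$, then $Y(S)\simeq Y(P)$.
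\end{lemma}

\begin{proof}
Write $S$ as a colimit of affine schemes. This reduces us to the case where $T$ is affine and $p:P\to T$ has a section $\sigma$. Full faithfulness follows from Lemma \ref{lem:isom}. Given $y\in Y(P)$, let $\calA$ be the algebra attached to $y$ and $p^*\sigma^*y$. It lies in $D^-(P)$ by quasi-compactness. The functor $p^*$ is an equivalence on derived algebras in $D^-$, as its unit and counit can be tested on complexes. Hence so is $\sigma^*$. The tautological map $\sigma^*\calA\to\calO_T$ therefore comes from a map $\calA\to\calO_P$, that is, from an isomorphism $y\simeq p^*\sigma^*y$.
\end{proof}

\begin{proposition}\label{prop:gluing}
The following hold.
\begin{enumerate}
\item If $A_1\to A_0\gets A_2$ are surjective on $\pi_0$, then $Y(A_1\times_{A_0}A_2)\simeq Y(A_1)\times_{Y(A_0)}Y(A_2)$. In particular, $Y$ is infinitesimally cohesive.
\item Let $T$ be a classical affine scheme with a map to $\A^r$. Let $K$, $\widetilde T$ and $E$ be the derived pullbacks to $T$ of the origin, its blow-up, and the exceptional divisor. Then $Y(T)\simeq Y(\widetilde T)\times_{Y(E)}Y(K)$.
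\item If $R$ is a classical quasi-excellent ring with an ideal $I$, then $Y(R)\simeq Y(\wh R)\times_{Y(\wh R^\circ)}Y(R^\circ)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Each square satisfies the hypothesis of Lemma \ref{lem:image}. For (1) this is Milnor patching \cite[Theorem 16.2.0.2]{SAG}, and for (3) it is the derived Beauville--Laszlo theorem \cite[\S5]{Bh}, \cite[\S7.4]{SAG}. For (2), write $p:\widetilde T\to T$ and $q:E\to K$. Both $p^*$ and $q^*$ are fully faithful. So the comparison functor is fully faithful, and its right adjoint sends $(M,N,M|_E\simeq q^*N)$ to $p_*M$. Suppose $p_*M=0$. The triangles $M(j+1)\to M(j)\to(q^*N)(j)$ give $p_*(M(j))=0$ for $-r<j\le0$. As $\widetilde T$ is closed in $\mathbf{P}^{r-1}_T$, this forces $M=0$, and then $N=0$. So the right adjoint is conservative, and the functor is an equivalence. The argument applies after any base change.

It remains to check that $Y(T)\simeq Y(S)$. In (1) and (2), the square is a cofiltered limit of uniformly truncated squares of the same kind that are of finite type over $k$. Since $Y$ is finitary, we may assume the square is of finite type, and then $S$ is an $h$-covering sieve. In (3), Popescu's theorem shows that $\Spec(\wh R)\sqcup R^\circ$ is a cofiltered limit of smooth covers of $\Spec(R)$. The limit preserving stack in groupoids $Y_\cl$ satisfies descent for such covers.
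\end{proof}

\subsection{Thickenings}

We next reduce formal algebraicity to a property of the reduced part. The construction is the usual one for infinitesimal neighbourhoods; compare \cite[Chapter 9]{GR}.

\begin{proposition}\label{prop:thick}
Let $Y$ be a finitary, infinitesimally cohesive \'etale sheaf with finite type diagonal. Let $Y_0\to Y$ be a nil-immersion from a reduced algebraic stack. Then:
\begin{enumerate}
\item $Y$ is a formal algebraic stack.
\item There are a noetherian $I$-adically complete ring $B$ and a representable smooth surjection $\Spf(B)\to Y_\cl$ whose pullback to $Y_0$ is $\Spec(B/I)$.
\item If $Y$ satisfies \emph{(A)}, then $Y$ is an algebraic stack.
\end{enumerate}
\end{proposition}

Every formal algebraic stack $Y$ satisfies these hypotheses. We write $Y_\red$ for $Y_0$, and call a map as in (2) a \emph{chart}.

\begin{proof}
By cohesiveness, the space of derivations of $Y$ at $y$ with values in $M$ is the loop space of the one with values in $M[1]$. So $Y$ has the almost perfect cotangent complex $e^*L_{\mathrm{Aut}(y)}[-1]$, where $e$ is the unit section.

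For (1), suppose we have an algebraic stack $Y_n$ over $Y$ for which $N=L_{Y_n/Y}$ is $1$-connective; this holds for $n=0$. The projection and the universal derivation are two maps $\Spec_{Y_n}(\calO\oplus N)\to Y_n$ over $Y$. Let $Y_{n+1}$ be their pushout, a square-zero extension of $Y_n$ by $N[-1]$. To construct it, note that the two pullbacks of a smooth affine atlas of $Y_n$ are isomorphic, and take the levelwise pushout of the resulting three smooth groupoids. Cohesiveness gives a map $Y_{n+1}\to Y$.

By construction, $L_{Y_n/Y}\to L_{Y_n/Y_{n+1}}$ has a retraction and is an isomorphism on $\pi_1$. So $L_{Y_{n+1}/Y}$ is $1$-connective, and $L_{Y_{n+1}/Y}|_{Y_n}\to L_{Y_n/Y}$ is null. It follows that $\colim Y_n\to Y$ has the unique lifting property for square-zero extensions. It is an equivalence on reduced rings, hence on all of $\Aff$.

For (2), let $Y^{(n)}\subset Y_\cl$ be the $n$-th infinitesimal neighbourhood of $Y_0$. Let $T\to Y_n$ be a map from an affine scheme. By the nullity above, any extension of $T\to Y$ across a square-zero extension lifts to $Y_{n+1}$. Hence $Y^{(n)}$ is a closed substack of $(Y_n)_\cl$, and is algebraic. A smooth affine atlas of $Y_0$ lifts successively to smooth atlases $\Spec(B_n)\to Y^{(n)}$ \cite[Tag 0CKI]{St}. Then $B=\lim B_n$ is noetherian, and $B_n=B/I^{n+1}$ for $I=\ker(B\to B_0)$ \cite[$0_{\mathrm I}$, 7.2.7--7.2.8]{EGA}.

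For (3), suppose $I$ is not nilpotent. Then there is a continuous map $B\to\Lambda$ to a complete discrete valuation ring with $I\Lambda\ne0$. After extending $\Lambda$, the resulting formal point comes from a map $\Spec(\Lambda)\to Y$. This factors through $Y_0$, so $I\Lambda=0$, a contradiction. Thus $Y_\cl$ is algebraic. Since $Y$ has a cotangent complex and is infinitesimally cohesive, it is algebraic as well \cite[Theorem C.0.9]{TV}.
\end{proof}

\section{Algebraization of formal points}

In this section, $Y$ is an $h$-sheaf with finite type diagonal and affine stabilizers. Fix a classical noetherian $I$-adically complete $k$-algebra $B$ and a formal point $\xi:\Spf(B)\to Y$. Our aim is the following statement, in which Tannaka duality is applied to a single stratum of $Y$.

\begin{proposition}\label{prop:effective}
Assume $B$ is reduced and quasi-excellent. Let $V\subset Y_\cl$ be an algebraic substack with affine diagonal, such that every map from a reduced scheme to $Y$ with image in $|V|$ factors through $V$. Suppose given an admissible blow-up $Z\to\Spec(B)$, an \'etale cover $\Spec(R)\to Z$, and a finite faithfully flat $\wh R$-algebra $C'$. If $\xi|_{\Spf(C')}$ extends to a map $\Spec(C')\to Y$ that carries $C'^\circ$ into $|V|$, then $\xi$ extends to $\Spec(B)$.
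\end{proposition}

Call a proper truncated derived $B$-scheme $Z$ of finite type \emph{good} if $\xi|_{\wh Z}$ extends to $Z$.

\begin{lemma}\label{lem:good}
For every such $Z$, the map $Y(Z)\to Y(\wh Z)$ is fully faithful. If the reduced irreducible components of $Z$ are good, so is $Z$. If some admissible blow-up of $\Spec(B)$ is good, so is $\Spec(B)$.
\end{lemma}

\begin{proof}
By the theorem on formal functions, $\Gamma(Z,M)\simeq\Gamma(\wh Z,M)$ for perfect $M$. Perfect complexes generate $D(Z)$, so $\calO_{\wh Z}$ pushes forward to $\calO_Z$, and Lemma \ref{lem:isom} gives the first claim.

Consider a square of proper $B$-schemes that is, locally on its final vertex, as in Proposition \ref{prop:gluing} (1) or (2). If the other three vertices are good, so is the final one. Indeed, the extensions are compatible by full faithfulness, so they glue. The completion of the glued point is $\xi$, since the isomorphisms on the pieces glue by Lemma \ref{lem:isom}.

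Unions of reduced closed subschemes, and square-zero extensions, are built from squares of type (1). This proves the second claim. For the third, choose generators of the ideal that is blown up, and form the square of type (2). The ideal $I$ is nilpotent on $K$ and $E$, so these are good. Each reduced component of $\widetilde T$ lies in the classical blow-up or over $V(I)$, so $\widetilde T$ is good too.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:effective}]
It is enough to show that $Z$ is good. The tensor powers of $C'$ over $\wh R$ are complete. So, by the full faithfulness in Lemma \ref{lem:good} and fppf descent, $\xi$ extends to $\Spec(\wh R)$. Let $\Spec(R^\bullet)$ be the \v{C}ech nerve of $\Spec(R)\to Z$. Full faithfulness again shows that the extension defines a point $\wh y\in\Tot Y(\wh{R^\bullet})$. The rings $\wh{R^m}$ are reduced, so $\wh y$ restricts to a point of $\Tot V((\wh{R^\bullet})^\circ)$.

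The map $B\to R$ is an $h$-cover on the closure of $B^\circ$, and we may replace $\Spec(B)$ by this closure by Lemma \ref{lem:good}. It is then descendable \cite[Proposition 11.25]{BS}. Mathew \cite[\S7]{Ma} has shown that $S\mapsto\APerf(\wh S^\circ)$ satisfies descent along descendable maps of connective $B$-algebras, with completions and tensor products derived. The maps from the derived tensor powers of $R$ over $B$ to the rings $R^m$ are surjective on $\pi_0$ and are equivalences away from $V(I)$. They therefore induce equivalences on punctured completions, and we get
\[ \APerf(Z^\circ)=\APerf(B^\circ)\simeq\Tot\APerf((\wh{R^\bullet})^\circ).\]
This equivalence matches the connective objects, since $\wh R^\circ\to Z^\circ$ is faithfully flat. By Theorem \ref{thm:BHL}, the restriction of $\wh y$ comes from a map $y^\circ:Z^\circ\to V$. Proposition \ref{prop:gluing} (3) now glues $\wh y$ and $y^\circ$ to a point of $\Tot Y(R^\bullet)=Y(Z)$, and this point extends $\xi$.
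\end{proof}

\section{Bounded sheaves with excision}

This section proves the main implication of Theorem \ref{thm:criterion}:

\begin{theorem}\label{thm:main}
An $h$-sheaf $Y$ with finite type diagonal and affine stabilizers that satisfies \emph{(B)} and \emph{(E)} is a formal algebraic stack.
\end{theorem}

We first find an open part of $Y$ whose reduction is algebraic. By induction, the completion along the complement has a chart. We then algebraize the part of this chart that is seen by reduced schemes.

Fix such a $Y$, and an $h$-cover $X\to Y$ with $X$ reduced and affine. Fibre products in this section are classical. Give $|Y|$ the quotient topology from $|X|$. Since $h$-covers are submersive, every map $T\to Y$ from a scheme is then continuous. We begin with two standard facts.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item Let $N$ be a finitely presented algebraic space over an aic valuation ring $W$. If $N$ has a section over an extension of $W$, then it has one over $W$. The same holds for sections through a given rational point of the generic fibre, or of the special fibre. In particular, $W$-points lift along $h$-covers.
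\item A monomorphism of noetherian algebraic spaces that is an $h$-cover is a nil-immersion.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), we may take the extension to be aic, hence strictly henselian, and so replace $N$ by an affine \'etale cover. The claim is then Robinson's model completeness theorem for algebraically closed valued fields, or the Nullstellensatz if $W$ is a field. In (2), the map is proper by the valuative criterion, and proper monomorphisms are closed immersions.
\end{proof}

The next lemma supplies the open part.

\begin{lemma}\label{lem:generic}
If $X$ is non-empty, there is a non-empty reduced algebraic substack $V\subset Y_\cl$ with affine diagonal, such that $U:=X\times_YV$ is an open subscheme of $X$ and is flat over $V$. Every map from a reduced scheme to $Y$ with image in $|V|$ factors through $V$.
\end{lemma}

\begin{proof}
Call a map from a valuation ring to $Y$ \emph{constant} if it factors through the spectrum of a field after an extension. We claim that, for some $y\in|Y|$, all such maps sending the closed point to $y$ are constant.

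If not, there are points $y_0,y_1,\dots$ and non-constant maps $\Spec(W_i)\to Y$ sending the closed point to $y_i$ and the generic point to $y_{i+1}$. After extensions, $W_0$ and $W_1$ are aic, the fraction field of $W_0$ is the residue field of $W_1$, and the two maps agree on this field. By (E), they glue to a map from the composite valuation ring. Repeating this, we get for each $n$ an aic valuation ring $W$ mapping to $Y$, with a chain of $n+1$ primes such that the map is non-constant between any two consecutive ones. Lift the map to $X$. Consecutive primes have distinct images in $X$, since otherwise the valuation ring between them would map to $X$ through a residue field. So $n\le\dim X$, a contradiction.

Fix such a $y$. Specializations in $X$ are realized by valuation rings, so the fibre of $X$ over $y$ is stable under generization. It thus contains a generic point of $X$. Choose an integral open neighbourhood $U_1$ of this point over which $X\times_YX\to X$ is flat. By Theorem \ref{thm:Artin}, $V_1:=[U_1/U_1\times_YU_1]$ is an integral algebraic stack. It is a substack of $Y_\cl$ with generic point $y$.

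Consider the monomorphism $m:X\times_YV_1\to X$, and let $x\in X$ lie over $y$. Every map from a valuation ring to $\Spec(\calO_{X,x})$ is constant in $Y$, so it lifts along $m$ after an extension. By Lemma \ref{lem:basic} (2) and reducedness, $m$ is an isomorphism over $\calO_{X,x}$. So $m$ is an isomorphism over an open $O\subset X$ containing the fibre over $y$. The complement of $m^{-1}(O)$ has constructible image in $V_1$, and this image misses $y$. Let $V\subset V_1$ be a non-empty open substack disjoint from it. Then $U$ is open in $X$. After shrinking $V$, the map $U\to V$ is flat, and $V$ is a gerbe over an affine scheme with affine inertia, so it has affine diagonal.

For the last claim, we may take the reduced scheme $T$ to be of finite type, as $|V|$ is open in $|Y|$. The monomorphism $T\times_YV\to T$ is an $h$-cover, since $T$ lifts $h$-locally to $U$. So it is an isomorphism.
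\end{proof}

Fix $V$ as in the lemma. For a closed subset of $|Y|$, the subfunctor of maps with image in that subset again satisfies the hypotheses of Theorem \ref{thm:main}. By noetherian induction, we may assume that this subfunctor $\wh Y$ is a formal algebraic stack for the closed subset $|Y|\setminus|V|$. Choose a chart $\xi:\Spf(B)\to\wh Y_\cl$ with ideal of definition $I$.

For a reduced $X'\in\Aff$ with a map to $Y$, put $P(X')=X'\times_Y\Spf(B)$. This formal algebraic space is adic and of finite type over $\Spf(B)$. It is also adic and smooth over the completion of $X'$ along the preimage of $|\wh Y|$. Choose an \'etale cover $\Spf(C(X'))\to P(X')$. Then $C(X')$ is the completion of a smooth $\calO(X')$-algebra, so it is reduced. The preimage of $|\wh Y|$ under $\Spec(C(X'))\to X'\to Y$ is $V(I)$. Write $C=C(X)$.

\begin{lemma}\label{lem:fibre}
The map $B\to C$ has closed image. For $g\in B$ and any quotient $C_1$ of $C\{1/g\}$ that is finite over $B\{1/g\}$, the map $(C\{1/g\}\otimes_{B\{1/g\}}C_1)^\circ\to C_1^\circ$ is flat.
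\end{lemma}

\begin{proof}
Let $W$ be an analytic point such that $W_\fp$ lifts. After localizing and enlarging, the lift is a map from $C$ to a complete aic valuation ring of rank one. Extend $W/\fp$ to a valuation ring of its residue field, and replace $W$ by the composite. Then $W$ is complete and aic, and we have a $B$-algebra map $C\to W_\fp$. Write $IW=(\pi)$.

The lift gives a point $x_1\in X(W_\fp)$, with compatible isomorphisms $x_1\simeq\xi$ in $Y(W_\fp/\pi^n\fp)$ for $n\ge0$. By (E), the points $x_1$ and $\xi|_{W/\fp}$ glue to a point of $Y(W)$, which lifts to some $x\in X(W)$. Now
\[ W/\pi^n\fp=W_\fp/\pi^n\fp\times_{\kappa(\fp)}W/\fp,\]
so Lemma \ref{lem:isom} gives compatible isomorphisms $x\simeq\xi$ over the rings $W/\pi^n\fp$. This is a map $\Spf(W)\to P(X)$ over $\Spf(B)$. It lifts to $\Spf(C)$, since $W$ is strictly henselian. So $W$ lifts.

For the second claim, $\xi|_{\Spf(C_1)}$ comes from a map $\Spec(C_1)\to X$ that carries $C_1^\circ$ into $U$. So the formal spectrum of $C\{1/g\}\otimes_{B\{1/g\}}C_1$ is \'etale over the completion of the algebraic space $X\times_Y\Spec(C_1)$. This space is flat over $C_1^\circ$, because $U\to V$ is flat. The claim follows from the flatness of completions of noetherian rings.
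\end{proof}

We can now identify the part of the chart that algebraizes.

\begin{lemma}\label{lem:B0}
Let $J_0=\ker(B\to C)$. Then $J_0$ vanishes on $P(X')$ for every reduced $X'\in\Aff$ over $Y$, and $\xi|_{\Spf(B/J_0)}$ extends to $\Spec(B/J_0)$.
\end{lemma}

\begin{proof}
Choose a reduced affine $h$-cover $X''\to X'$ that lifts to $X$. Then $J_0$ vanishes on $P(X'')$, hence in the completion of $C(X')\otimes_{\calO(X')}\calO(X'')$. The spectrum of this completion surjects onto $\Spec(C(X'))$, because every point of the latter specializes into $V(I)$, and specializations lift along $h$-covers. As $C(X')$ is reduced, this proves the first claim.

Let $J$ be as in Theorem \ref{thm:K}. Since $C$ is reduced, $(C/JC)^\circ=C^\circ$. By Lemma \ref{lem:fibre} and Theorem \ref{thm:K}, we may apply Proposition \ref{prop:sections} to $B/J\to C/JC$. On the resulting ring $C'$, the point $\xi$ extends to a map $\Spec(C')\to X\to Y$ that carries $C'^\circ$ into $|V|$. By Proposition \ref{prop:effective}, $\xi$ extends to $\Spec(B/J)$. Finally, $V(J_0)=V(J)\cup V(I)$, so Lemma \ref{lem:good} finishes the proof.
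\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $Y^\flat\subset Y_\cl$ consist of the points that factor, Zariski locally, through a reduced $k$-scheme of finite type. It is limit preserving. The ring $B_0=B/J_0$ is reduced, so Lemma \ref{lem:B0} gives a map $\Spec(B_0)\to Y^\flat$. The same lemma shows that $\Spf(B)\times_YY^\flat=\Spf(B_0)$. Since $\xi$ is a chart, $\Spec(B_0)\to Y^\flat$ is therefore formally versal along $V(I)$.

We now use Artin algebraization for pairs \cite[Theorem 1.1]{AHHR}. It applies to any limit preserving category fibred in groupoids over an excellent affine base, and to any formally versal map from an affine scheme that is complete along a closed subscheme of finite type. It yields an affine scheme $T$ of finite type, a closed subscheme $T_0$, a map $T\to Y^\flat$, and an isomorphism over $Y^\flat$ between $\Spf(B_0)$ and the completion of $T$ along $T_0$. As $B_0$ is reduced, we may assume $T$ is reduced.

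Let $X'\in\Aff$ be reduced and map to $Y$. The completion of $X'\times_YT$ along the preimage of $T_0$ is $X'\times_Y\Spf(B_0)=P(X')$. Hence, in a neighbourhood of the preimage of $T_0$, the projection $X'\times_YT\to X'$ is smooth, and the preimages of $T_0$ and $|\wh Y|$ agree.

Let $t_1\in T\setminus T_0$ specialize to a point of $T_0$. Lift this specialization along the $h$-cover $X\times_YT\to T$. By the previous paragraph, the lift of $t_1$ lies in $U\times_VT$, at a point where this space is smooth over $U$. As $U\to V$ is flat, $T$ maps smoothly to $V$ near $t_1$. So, after shrinking $T$ around $T_0$, the scheme $T\setminus T_0$ maps smoothly to $V$.

Let $S$ be the disjoint union of $T$ and a smooth atlas of $V$. We have shown that $X'\times_YS\to X'$ is smooth for each reduced $X'$, and it is surjective because $T_0$ covers $|\wh Y|$. Since $S$ is itself reduced, $S\times_YS\rightrightarrows S$ is a smooth groupoid. Its quotient $Y_0$ is a reduced algebraic substack of $Y_\cl$, through which $X\to Y$ factors. By Lemma \ref{lem:basic} (2), $Y_0\to Y$ is a nil-immersion. We conclude by Propositions \ref{prop:gluing} (1) and \ref{prop:thick}.
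\end{proof}

\section{Quotients}

We now deduce the results stated in the introduction. Note first that algebraic stacks satisfy (B), (E) and (A). This is seen by lifting to a smooth affine atlas. For (E), lift the point over $W/\fp$, extend the resulting lift over $\kappa(\fp)$ to the henselian ring $W_\fp$, and glue in the atlas. It follows that a formal algebraic stack $Y$ satisfies (B) and (E), as these conditions only involve $Y_\red$.

Recall also that $\APerf$ satisfies derived $h$-descent \cite[\S3]{HLP}. In particular, quasi-affine schemes are $h$-sheaves. So are algebraic spaces: their diagonals are quasi-affine, and the pullback of an affine \'etale atlas descends along any $h$-cover \cite{Ry}.

To apply Theorem \ref{thm:main} to a quotient, we need its diagonal to be representable. This follows from the theorem itself.

\begin{lemma}\label{lem:spaces}
Let $T'\to T$ be an $h$-cover in $\Aff$, and let $Q$ be an $h$-sheaf over $T$. If $Q'=Q\times_TT'$ is an algebraic space, then so is $Q$.
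\end{lemma}

\begin{proof}
Suppose first that $Q'\to T'$ is a closed immersion. Its derived algebra of functions is almost perfect, so it descends to $T$. Connectivity, and surjectivity of the unit on $\pi_0$, can be checked on residue fields. So $Q\to T$ is a closed immersion.

Suppose next that $Q$ has finite type diagonal. Its stabilizers are trivial, and $Q'\to Q$ is an $h$-cover. Conditions (E) and (A) hold for $T$ and $Q'$. They follow for $Q$, since a point of $T$ over an aic valuation ring lifts to $T'$, and a point over a complete discrete valuation ring lifts after an extension. By Theorem \ref{thm:main} and Proposition \ref{prop:thick} (3), $Q$ is an algebraic space.

If $Q'$ is separated, the first case applies to the diagonal of $Q\to T$, so the second applies to $Q$. In general, the diagonal of $Q'$ is separated, and we repeat the argument.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
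Given Theorem \ref{thm:main}, Proposition \ref{prop:thick} (3) and the remarks above, it remains to show that a formal algebraic stack $Y$ with affine stabilizers is an $h$-sheaf. Let $Y^h$ be its sheafification. Algebraic spaces are $h$-sheaves, so $Y\to Y^h$ is a monomorphism. By Lemma \ref{lem:spaces}, $Y^h$ has finite type diagonal. It is bounded, and it agrees with $Y$ on aic valuation rings by Lemma \ref{lem:basic} (1). So $Y^h$ is a formal algebraic stack by Theorem \ref{thm:main}.

On classical rings, $Y_\red\to Y^h_\red$ is a monomorphism. It is also an $h$-cover, so it is an isomorphism. Thus $Y$ and $Y^h$ agree on reduced rings. Both are infinitesimally cohesive, so the subfunctor $Y\subset Y^h$ is closed under square-zero extensions. Hence $Y=Y^h$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quotient}]
Let $Y$ be the colimit of $X_\bullet$ in $h$-sheaves. Groupoids in an $\infty$-topos are effective, so $X_\bullet$ is the \v{C}ech nerve of the $h$-cover $X_0\to Y$. By Lemma \ref{lem:spaces}, $Y$ has finite type diagonal, and its stabilizers are affine. By Lemma \ref{lem:basic} (1), $Y(W)$ is the groupoid $X_\bullet(W)$ for every aic valuation ring $W$. So (2) is condition (E) for $Y$, and it holds exactly when $Y$ is a formal algebraic stack.

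Conversely, any formal algebraic stack as in (1) is an $h$-sheaf by Theorem \ref{thm:criterion}, so it equals $Y$. The last assertion is $h$-descent for $\APerf$.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:groupoid} and \ref{cor:image}]
Let $Y\subset F$ be the subfunctor in Corollary \ref{cor:image}. It is an $h$-sheaf, and $X\to Y$ is an $h$-cover. To check (E), take $y_1\in Y(W_\fp)$ and $y_2\in Y(W/\fp)$, identified over $\kappa(\fp)$.

If $f$ is universally open, lift $y_2$ to $X$. This gives a rational point of the special fibre of $X\times_Y\Spec(W_\fp)$. It is a specialization of a point of the generic fibre, so it lies on a section by Lemma \ref{lem:basic} (1). If $f$ is universally closed, lift $y_1$ to $X$ instead. This gives a rational point of the generic fibre of $X\times_Y\Spec(W/\fp)$. It specializes to the special fibre, so again it lies on a section. In both cases we have compatible lifts of $y_1$ and $y_2$, and we glue them in $X$.

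For Corollary \ref{cor:groupoid}, take $F$ to be the quotient $h$-sheaf. The map $X_0\to F$ is universally open or closed, as these properties are $h$-local on the target.
\end{proof}

\section{The hypotheses are needed}\label{sec:examples}

In the following examples, $k=\mathbf{C}$.

\begin{example}[Excision]
Let $X_\bullet$ be the \v{C}ech nerve of the map $\A^2\to\A^2$ given by $(x,y)\mapsto(x,xy)$. Its quotient is the image $h$-sheaf $Y\subset\A^2$. Let $W$ be an aic valuation ring of rank two, with primes $0\subset\fp\subset\fm$. Choose $0\ne a\in\fp$ and $u\in\fm\setminus\fp$. The point $(ua,a)$ lies in $Y$ over $W_\fp$ and over $W/\fp$, but not over $W$. So $Y$ satisfies (D) and (B), but is not a formal algebraic stack.
\end{example}

\begin{example}[Boundedness]
Let $Y\subset\A^2=\Spec k[x,z]$ consist of the maps with image in $\{x\ne0\}\cup\{0\}$. It satisfies (D) and (E). On any finite type scheme over $Y$, we have $z^N\in(x)$ for some $N$. But $Y$ contains the points $(a^n,a)$ for all $n$, where $a$ is a non-zero non-unit in a valuation ring of rank one. So $Y$ is not bounded.
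\end{example}

\begin{example}[The derived structure]
For a line $L\subset\mathbf{P}^2$, the classical equivalence relation $\Delta\cup(L\times L)$ is proper, so it satisfies condition (2) of Theorem \ref{thm:quotient}. It has no quotient, because a curve of positive self-intersection cannot be contracted.
\end{example}

\begin{example}[Affine stabilizers]
Let $S$ be a normal affine surface with one singular point $s$, and with a resolution $S'\to S$ whose exceptional curve $\Gamma$ is a rational curve with one node. In classical $h$-sheaves, $S=S'\sqcup_\Gamma\{s\}$ \cite[Theorem 2.9]{BS}. Glue the trivial $\Z$-gerbes on $S'$ and $\{s\}$ using the universal cover of $\Gamma$, and pull the result back to the derived $h$-site of $S$. Choose a point of infinite order on an elliptic curve $E$, and push the gerbe forward along the resulting map $\Z\to E$.

This gives an $E$-gerbe $Y\to S$ for the $h$-topology. It is trivialized over $S'$ and over $s$, and the trivializations differ on $\Gamma$ by an $E$-torsor $\gamma$ of infinite order. By Lemma \ref{lem:spaces}, $Y$ has finite type diagonal and $Y\times_SS'=S'\times BE$. As in the proof of that lemma, $Y$ satisfies (D), (B), (E) and (A).

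Suppose $Y$ were a formal algebraic stack. It would be algebraic by Proposition \ref{prop:thick} (3). It would also be smooth over $S$, as the Tor-amplitude of $L_{Y/S}$ can be computed over $S'$. A section over an \'etale neighbourhood of $s$ would then extend $\gamma$ to an $E$-torsor on a regular noetherian scheme. Such torsors have finite order \cite[XIII 2.6]{Ray}, a contradiction. So Theorem \ref{thm:criterion} fails for $Y$, and Theorem \ref{thm:quotient} fails for the proper groupoid $S'\times_YS'\rightrightarrows S'$.
\end{example}

\begin{thebibliography}{AHHR}
\bibitem[AHHR]{AHHR} J. Alper, D. Halpern-Leistner, J. Hall and D. Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, Forum Math. Sigma 12 (2024).
\bibitem[A70]{A70} M. Artin, \emph{Algebraization of formal moduli II}, Ann. of Math. 91 (1970).
\bibitem[A74]{A74} M. Artin, \emph{Versal deformations and algebraic stacks}, Invent. Math. 27 (1974).
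\bibitem[Bh]{Bh} B. Bhatt, \emph{Algebraization and Tannaka duality}, Camb. J. Math. 4 (2016).
\bibitem[BHL]{BHL} B. Bhatt and D. Halpern-Leistner, \emph{Tannaka duality revisited}, Adv. Math. 316 (2017).
\bibitem[BM]{BM} B. Bhatt and A. Mathew, \emph{The arc-topology}, Duke Math. J. 170 (2021).
\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).
\bibitem[BL]{BL} S. Bosch and W. L\"utkebohmert, \emph{Formal and rigid geometry II}, Math. Ann. 296 (1993).
\bibitem[BMN]{BMN} L. Brantner, K. Magidson and J. Nuiten, \emph{Formal integration of derived foliations}, arXiv:2502.05257.
\bibitem[EG]{EG} M. Emerton and T. Gee, \emph{``Scheme-theoretic images'' of morphisms of stacks}, Algebr. Geom. 8 (2021).
\bibitem[EGA]{EGA} A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique}, Publ. Math. IH\'ES (1960--1967).
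\bibitem[GR]{GR} D. Gaitsgory and N. Rozenblyum, \emph{A study in derived algebraic geometry, Volume II}, Amer. Math. Soc., 2017.
\bibitem[Gra]{Gra} H. Grauert, \emph{Set theoretic complex equivalence relations}, Math. Ann. 265 (1983).
\bibitem[HLP]{HLP} D. Halpern-Leistner and A. Preygel, \emph{Mapping stacks and categorical notions of properness}, Compos. Math. 159 (2023).
\bibitem[HS]{HS} C. Huneke and I. Swanson, \emph{Integral closure of ideals, rings, and modules}, Cambridge Univ. Press, 2006.
\bibitem[KST]{KST} M. Kerz, F. Strunk and G. Tamme, \emph{Algebraic $K$-theory and descent for blow-ups}, Invent. Math. 211 (2018).
\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Quotients by finite equivalence relations}, with an appendix by C. Raicu, MSRI Publ. 59 (2012).
\bibitem[Ku]{Ku} N. Kuhlmann, \emph{\"Uber holomorphe Abbildungen komplexer R\"aume}, Arch. Math. 15 (1964).
\bibitem[KS]{KS} K. Kurano and K. Shimomoto, \emph{Ideal-adic completion of quasi-excellent rings (after Gabber)}, Kyoto J. Math. 61 (2021).
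\bibitem[SAG]{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.
\bibitem[Ma]{Ma} A. Mathew, \emph{Faithfully flat descent of almost perfect complexes in rigid geometry}, J. Pure Appl. Algebra 226 (2022).
\bibitem[MM]{MM} A. Mathew and S. Mondal, \emph{Affine stacks and derived rings}, preprint, 2025.
\bibitem[MS]{MS} J. Mundinger and S. Sahai, \emph{Tannakian reconstruction in derived algebraic geometry}, arXiv:2608.00999.
\bibitem[Rak]{Rak} A. Raksit, \emph{Hochschild homology and the derived de Rham complex revisited}, arXiv:2007.02576.
\bibitem[Ray]{Ray} M. Raynaud, \emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes}, Lecture Notes in Math. 119, 1970.
\bibitem[Ry]{Ry} D. Rydh, \emph{Submersions and effective descent of \'etale morphisms}, Bull. Soc. Math. France 138 (2010).
\bibitem[St]{St} \emph{The Stacks project}.
\bibitem[Te]{Te} M. Temkin, \emph{On local properties of non-Archimedean analytic spaces}, Math. Ann. 318 (2000).
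\bibitem[TV]{TV} B. To\"en and G. Vezzosi, \emph{Homotopical algebraic geometry II}, Mem. Amer. Math. Soc. 193 (2008).
\end{thebibliography}

\end{document}
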